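# Gelfand pairs in ribbon categories and related Macdonald–Koornwinder polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multiplicity-free algebras in an arbitrary semisimple ribbon category whose constituents are indexed by the lattice points of a convex cone. No Lie algebra, root system or fibre functor is assumed. We show that the zonal spherical functions of such an algebra are Laurent polynomials. If their extreme coefficients do not vanish, the cone is a Weyl chamber and the spherical functions are Macdonald–Koornwinder polynomials. As an application, a ribbon category with a highest weight theory, a definite twist and positive dimensions has the fusion rules of a semisimple Lie group.

## 0. Introduction

This paper shows that the braiding is the reason why zonal spherical functions on quantum homogeneous spaces are Macdonald–Koornwinder polynomials. We consider an algebra $A=\bigoplus_\lambda V_\lambda$ in a semisimple ribbon category, where $\lambda$ runs through the lattice points of a convex cone. We assume that $V_{\lambda+\mu}$ is the top component of $V_\lambda V_\mu$ and that the braiding acts there by $q^{(\lambda,\mu)}$. Nothing is assumed about the symmetries of the cone. Under a non-vanishing condition, we construct a Weyl group having the cone as a chamber, and identify the spherical functions of $A$ with the Macdonald–Koornwinder polynomials of its root system (Theorem 5.2). The same holds for two algebras linked by a multiplicity-free bimodule. Applied to the categorical analogue of the pair $(G\times G,G)$, this derives Weyl's character formula from the ribbon axioms (Theorem 5.5).

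The first identification of this kind is due to Koornwinder [K2], who found Askey–Wilson polynomials on the quantum $SU(2)$ group. Noumi [N] obtained Macdonald polynomials in higher rank. Dijkhuizen and Noumi [DN] treated the quantum projective spaces, which are our starting point, and with Sugitani [NDS] the Grassmannians. Letzter [L1], [L2] gave a general theory for quantum symmetric pairs with reduced restricted root system. It was extended by Meereboer [Me] and Schlösser [S], and the last Satake type was settled by Han [Ha]. These works start from $U_q(\mathfrak g)$ and a known restricted root system, and they rest on explicit radial part computations, at least in rank one. They also determine the parameters of the polynomials, and [DN], [S] allow more general pairs of coideals than we do. Our theorem does not replace those results. It shows that no other polynomials can occur, whatever the category.

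Our method has several precedents. Leonard [Le] characterized the Askey–Wilson family by duality. Etingof and Kirillov [EK] proved the symmetry of Macdonald polynomials of type $A$ with ribbon graphs. We define spherical functions through the map $A\otimes A\to\operatorname{End}(A)$ that defines Azumaya algebras in [VZ]. The final reduction to the leading coefficient of a (quasi-)minuscule operator follows [L2]. Reconstruction theorems such as [KW] take the fusion rules of a Lie group as a hypothesis, whereas in Theorem 5.5 they are the conclusion.

Sections 1 and 2 fix the categorical setting and recall the polynomials. In section 3 we define the spherical functions and three families of operators acting on them. In section 4 we obtain the Weyl group as a Galois group. Section 5 contains the main theorem and its applications. The computation of the leading coefficient of our operators is left to section 6.

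## 1. Preliminaries on ribbon categories

Fix a real number $q>0$ with $q\neq1$, a Euclidean space $\mathfrak a\ne0$, and a lattice $\Lambda\subset\mathfrak a$. Fix also a convex cone $\mathfrak a^+$ which is generated by finitely many lattice vectors, has non-empty interior, and contains no line. Put $\Lambda^+=\Lambda\cap\mathfrak a^+$. Write $\nu\le\lambda$ if $(\lambda-\nu,v)\ge0$ for all $v\in\mathfrak a^+$. Intervals for this order are bounded, and $\nu\le\lambda$ implies $|\nu|\le|\lambda|$ when $\nu\in\mathfrak a^+$.

Let $\mathcal C$ be a $\mathbb C$-linear semisimple ribbon category with finite-dimensional Hom spaces, simple unit $\mathbf 1$, braiding $c$ and twist $\theta$. We allow infinite direct sums. We write $c^+=c$ and $c^-_{X,Y}=c_{Y,X}^{-1}$.

Let $V_\lambda$ ($\lambda\in\Lambda^+$) be pairwise non-isomorphic simple objects with $V_0=\mathbf 1$. Assume that the family is closed under duality, $V_\lambda^*\cong V_{\lambda^*}$, and that
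$$\operatorname{Hom}(V_\lambda\otimes V_\mu,V_\nu)=0\ \text{ unless }\nu\le\lambda+\mu,\qquad \dim\operatorname{Hom}(V_\lambda\otimes V_\mu,V_{\lambda+\mu})=1. \tag{1.1}$$
The category may have other simple objects. The component of a morphism $V_\lambda\otimes V_\mu\to\bigoplus V_\nu$ in $V_{\lambda+\mu}$ is called its *Cartan component*.

**Definition 1.1** — A *Gelfand algebra* is an associative unital multiplication $m$ on $A=\bigoplus_{\lambda\in\Lambda^+}V_\lambda$ such that:

- (G1) the Cartan components $m_{\lambda\mu}$ are non-zero;
- (G2) the components $V_{\lambda^*}\otimes V_\lambda\to V_0$ are non-zero;
- (G3) $m_{\mu\lambda}\circ c=q^{(\lambda,\mu)}m_{\lambda\mu}$.

By (1.1), the two sides of (G3) are always proportional, so (G3) only prescribes the constant. Simple objects have non-zero dimension. Hence by (G2) there is a unique $\omega_\lambda:\mathbf 1\to V_{\lambda^*}\otimes V_\lambda$ with $m\,\omega_\lambda=1$.

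**Definition 1.2** — Let $A,B$ be Gelfand algebras on the same family $(V_\lambda)$. A *line bundle* is an $A$–$B$-bimodule $M=\bigoplus_{\mu\in\Lambda^+}U_\mu$ with the following properties. The $U_\mu$ are pairwise non-isomorphic simple objects. Condition (1.1) holds with $V_\mu,V_\nu$ replaced by $U_\mu,U_\nu$. Both actions $l:A\otimes M\to M$ and $r:M\otimes B\to M$ have non-zero Cartan components.

The basic example is $M=B=A$. We always normalize $\omega_\lambda$ by the multiplication of $A$. Rigidity gives
$$\operatorname{Hom}(V_\kappa\otimes U_\mu,U_{\mu+\nu})\neq0\ \Longrightarrow\ -\kappa^*\le\nu\le\kappa. \tag{1.2}$$
Put $r^\pm=r\circ c^\pm:B\otimes M\to M$. The bimodule and hexagon axioms give
$$r^\pm(1\otimes l)=l(1\otimes r^\pm)(c^\pm\otimes1),\qquad r^+(1\otimes r^+)=r^+(mc\otimes1). \tag{1.3}$$

**Lemma 1.3** — *There are non-zero constants $\epsilon^\pm_\lambda$ and $\gamma_{\lambda,\nu}$, independent of $\mu$, such that:*

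*(i) $r^\pm=\epsilon_\lambda^\pm q^{\pm(\lambda,\mu)}\,l$ on the component $V_\lambda\otimes U_\mu\to U_{\lambda+\mu}$;*

*(ii) $r^-=\gamma_{\lambda,\nu}\,q^{2(\nu,\mu)}\,r^+$ on the component $V_\lambda\otimes U_{\mu+\nu}\to U_\mu$.*

*Proof.* Define $\epsilon^\pm_\lambda$ by (i) for $\mu=0$. On the component $V_\lambda\otimes V_\mu\otimes U_0\to U_{\lambda+\mu}$, (1.3) and (G3) give
$$r^\pm(1\otimes l)=\epsilon^\pm_\lambda\, l(mc^\pm\otimes1)=\epsilon^\pm_\lambda q^{\pm(\lambda,\mu)}\,l(1\otimes l).$$
This proves (i).

Let $\theta_\lambda$ and $\Theta_\mu$ be the twists of $V_\lambda$ and $U_\mu$. On a component $V_\lambda\otimes U_\mu\to U_{\mu'}$ we have $r^+=\Theta_{\mu'}(\theta_\lambda\Theta_\mu)^{-1}r^-$. By (i), $\Theta_{\mu+\nu}/\Theta_\mu$ is a constant multiple of $q^{2(\nu,\mu)}$ for $\nu\in\Lambda^+$. Taking differences, the same holds for all $\nu\in\Lambda$. This gives (ii). ∎

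## 2. Preliminaries on Macdonald–Koornwinder polynomials

Let $\mathbb T=\operatorname{Hom}(\Lambda,\mathbb C^\times)$. Let $\mathbb C[\Lambda]=\bigoplus\mathbb Cx^\nu$ be its coordinate ring and $\mathbb K$ its function field. For $\mu\in\mathfrak a$, let $q^\mu\in\mathbb T$ be the point where $x^\nu=q^{(\nu,\mu)}$. The points $q^\mu$ with $\mu\in\Lambda^+$ are Zariski dense, by the linear independence of characters. We therefore identify a Laurent polynomial $f$ with the function $\mu\mapsto f(q^\mu)$ on $\Lambda^+$.

Put $T_\nu f(x)=f(q^\nu x)$. A *difference operator* is a finite sum $\sum a_\nu T_\nu$ with $a_\nu\in\mathbb K$. Call $v\in\mathfrak a$ *generic* if $(\cdot,v)$ is injective on $\Lambda$. Such a $v$ orders $\Lambda$ totally, and every $f\in\mathbb K^\times$ has a leading exponent $\deg_vf\in\Lambda$.

For the rest of this section, suppose that $\mathfrak a^+$ is a chamber of a finite reflection group $W$ preserving $\Lambda$. The primitive vectors of $\Lambda$ orthogonal to the mirrors form a reduced root system $R$. For $\alpha\in R$ write
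$$q^{(\nu,\alpha)}=q_\alpha^{\,n_\alpha(\nu)},$$
where $n_\alpha:\Lambda\to\mathbb Z$ is onto and $n_\alpha(\alpha)>0$. Either $n_\alpha=\alpha^\vee$ or $n_\alpha=\frac12\alpha^\vee$. In the second case we call $\alpha$ *even*. The even roots are the short roots of those components $B_n$ ($n\ge1$) whose lattice $\mathbb Z^n$ is an orthogonal summand of $\Lambda$.

Choose non-zero parameters, constant on $W$-orbits, and put
$$r_\alpha(u)=\frac{1-t_\alpha u}{1-u}\quad(\alpha\text{ not even}),\qquad r_\alpha(u)=\frac{\prod_{i=1}^4(1-a_{\alpha,i}u)}{(1-u^2)(1-q_\alpha u^2)}\quad(\alpha\text{ even}), \tag{2.1}$$
$$A_\nu(x)=\prod_{\alpha:\ n_\alpha(\nu)>0}\ \prod_{j=0}^{n_\alpha(\nu)-1}r_\alpha(q_\alpha^jx^\alpha)\qquad(\nu\in\Lambda). \tag{2.2}$$
For each irreducible component $R_i$, let $\kappa_i$ be a dominant shortest non-zero vector of $\Lambda\cap\mathbb RR_i$. Then
$$\Lambda\cap\operatorname{conv}(W\kappa_i)=W\kappa_i\cup\{0\}, \tag{2.3}$$
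so $\kappa_i$ is minuscule or quasi-minuscule. The operators of Macdonald [M] and Koornwinder [K1] are
$$\mathcal M_i=\sum_{\nu\in W\kappa_i}A_\nu\,(T_\nu-1).$$

By *Macdonald–Koornwinder polynomials* we mean elements $P_\lambda=x^\lambda+(\text{lower terms})$ of $\mathbb C[\Lambda]^W$ which are eigenfunctions of every difference operator that preserves $\mathbb C[\Lambda]^W$ and commutes with the $\mathcal M_i$. These operators include the commuting families of [Ch] and [vD]. So the $P_\lambda$ are the usual polynomials whenever those families have simple spectrum. For $\Lambda=\mathbb Z$ they are the Askey–Wilson polynomials [AW].

The following fact is known (cf. [LS]).

**Lemma 2.1** — *Any two difference operators commuting with all the $\mathcal M_i$ commute with each other.*

*Proof.* Fix a generic $v$. A non-zero difference operator has a leading part $x^\beta\sum s_\nu T_\nu$, where $\beta$ is the largest $\deg_v$ of a coefficient and the $s_\nu$ are constants. Leading parts multiply. For $\mathcal M_i$ we have $\beta=0$ and $s_\nu\ne0$ for all $\nu\in W\kappa_i$.

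So for a non-zero operator commuting with all $\mathcal M_i$, the exponent $\beta$ is orthogonal to every $W\kappa_i$, and hence $\beta=0$. The leading parts of two such operators cancel in their commutator, which must therefore vanish. ∎

## 3. Spherical functions and three families of operators

We return to an arbitrary cone $\mathfrak a^+$ and fix a line bundle $M$. By Schur's lemma, $\operatorname{End}(M)$ is the algebra of all functions on $\Lambda^+$. For a morphism $\xi:X\to A\otimes B$ put
$$Y(\xi)=l(1\otimes r^+)(\xi\otimes1):X\otimes M\to M.$$
Associativity and (1.3) give four rules:
$$\begin{aligned}
l\,(1\otimes Y(\xi))&=Y\big((m\otimes1)(1\otimes\xi)\big),& Y(\xi)(1\otimes l)&=Y\big((m\otimes1)(1\otimes c)(\xi\otimes1)\big),\\
r^+(1\otimes Y(\xi))&=Y\big((1\otimes m)(\xi\otimes1)c\big),& Y(\xi)(1\otimes r^+)&=Y\big((1\otimes mc)(\xi\otimes1)\big).
\end{aligned}\tag{3.1}$$

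The $\omega_\lambda$ form a basis of $\operatorname{Hom}(\mathbf 1,A\otimes B)$, which plays the role of the space of biinvariant functions. We define the *spherical functions* and their span by
$$\varphi_\lambda=Y(\omega_\lambda)\in\operatorname{End}(M),\qquad \mathcal H=\sum_\lambda\mathbb C\varphi_\lambda .$$
For $M=B=A$ we write $\varphi^A_\lambda$. Proposition 5.3 will show that, for quantum groups, $\varphi_\lambda$ is the restriction of a zonal spherical function to the torus.

**Proposition 3.1** — *The function $\varphi_\kappa$ is a Laurent polynomial all of whose exponents are $\le\kappa$.*

*Proof.* Fix a generic $v$ in the interior of $\mathfrak a^+$. Let $\nu_1,\dots,\nu_N$ be the lattice points with $\nu\le\kappa$ and $(\nu+\kappa^*,v)\ge0$, listed by decreasing $(\nu,v)$. We claim that
$$\prod_{i=1}^N\big(T_\lambda-q^{(\nu_i,\lambda)}\big)\,\varphi_\kappa=0\qquad(\lambda\in\Lambda^+), \tag{3.2}$$
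where $T_\lambda f(\mu)=f(\mu+\lambda)$.

Let $\rho_n:V_\lambda^{\otimes n}\otimes U_\mu\to U_{\mu+n\lambda}$ be the iterated Cartan component of $r^+$. It is non-zero. By (1.3) and (G3), braiding two adjacent factors $V_\lambda$ multiplies it by $q^{(\lambda,\lambda)}$.

Say that $\xi:V_\lambda^{\otimes n}\to A\otimes B$ has *symbol* $f$ if $Y(\xi)$ maps $V_\lambda^{\otimes n}\otimes U_\mu$ into $\bigoplus_{\mu'\le\mu+n\lambda}U_{\mu'}$ with top component $f(\mu)\rho_n$. In that case the second line of (3.1) shows that $(1\otimes m)(\xi\otimes1)$ has symbol $q^{-n(\lambda,\lambda)}f$, and that $(1\otimes mc)(\xi\otimes1)$ has symbol $T_\lambda f$. Define
$$\xi_0=\omega_\kappa,\qquad \xi_{n+1}=\big(1\otimes(mc-q^{(n\lambda+\nu_{n+1},\lambda)}m)\big)(\xi_n\otimes1).$$
Then the symbol of $\xi_N$ is the left-hand side of (3.2).

By induction, $\xi_n$ takes values in the sum of the $V_{\kappa^*}\otimes V_{n\lambda+\nu}$ with $\nu\le\kappa$ and $\nu\notin\{\nu_1,\dots,\nu_n\}$. Indeed, in passing from $\xi_n$ to $\xi_{n+1}$ the index $\nu$ cannot increase. The value $\nu_{n+1}$ can only arise from a Cartan component, and that component vanishes by (G3).

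So only indices with $(\nu+\kappa^*,v)<0$ occur in $\xi_N$. By (1.2), $Y(\xi_N)$ then has no component in $U_{\mu+N\lambda}$. This proves (3.2).

The monoid $\Lambda^+$ is finitely generated, so by (3.2) the translates of $\varphi_\kappa$ span a finite-dimensional space. On this space the $T_\lambda$ commute and have positive eigenvalues. Moreover $T_\lambda$ is diagonalizable when the numbers $(\nu_i,\lambda)$ are distinct. Every $\lambda$ is a difference of two such elements, so all $T_\lambda$ are diagonalizable. A joint eigenfunction is a multiple of $\mu\mapsto q^{(\zeta,\mu)}$, where $\prod_i(\zeta-\nu_i,\lambda)=0$ for all $\lambda\in\Lambda^+$. Hence $\zeta$ is one of the $\nu_i$. ∎

**Definition 3.2** — The line bundle $M$ is *non-degenerate* if, for every $\lambda$, the coefficients of $x^\lambda$ and $x^{-\lambda^*}$ in $\varphi_\lambda$ are non-zero. The algebra $A$ is non-degenerate if it is so as a bimodule over itself.

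This is the counterpart of the non-vanishing of the highest weight component of a spherical vector [DN, Prop. 3.2].

For $\kappa\in\Lambda^+$ and $f\in\operatorname{End}(M)$ define
$$\begin{aligned}D_\kappa f&=l\,(1\otimes f\,l)(\omega_\kappa\otimes1),\\ E_\kappa f&=l\,(1\otimes f\,r^+)(\omega_\kappa\otimes1),\\ F^\pm_\kappa f&=r^\pm(1\otimes f\,l)(\omega_\kappa\otimes1).\end{aligned}$$
Note that $D_\kappa1=1$. By (1.2),
$$(D_\kappa f)(\mu)=\sum_{-\kappa^*\le\nu\le\kappa}d_{\kappa,\nu}(\mu)f(\mu+\nu),$$
where $d_{\kappa,\nu}(\mu)=0$ if $\mu+\nu\notin\Lambda^+$. The operators $E_\kappa$ and $F^\pm_\kappa$ have the same form, with coefficients $e_{\kappa,\nu}$ and $f^\pm_{\kappa,\nu}$. Writing $\doteq$ for equality up to a non-zero constant factor, Lemma 1.3 gives
$$e_{\kappa,\kappa}\doteq x^\kappa d_{\kappa,\kappa},\qquad f^+_{\kappa,-\kappa^*}\doteq x^{\kappa^*}d_{\kappa,-\kappa^*},\qquad f^-_{\kappa,\nu}\doteq x^{2\nu}f^+_{\kappa,\nu}. \tag{3.3}$$

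**Proposition 3.3** — *The space $\mathcal H$ is an algebra, and it is stable under $D_\kappa$, $E_\kappa$ and $F^+_\kappa$. Moreover:*

*(i) $D_\kappa\varphi_\lambda=Q_\kappa(\lambda)\varphi_\lambda$, where $Q_\kappa(\lambda)=\varphi^A_\lambda(\kappa)$;*

*(ii) $E_\kappa\varphi_\lambda-q^{(\kappa,\lambda)}\varphi_\kappa\varphi_\lambda$ is a combination of the $\varphi_\nu$ with $\nu<\kappa+\lambda$;*

*(iii) $E_\kappa F^-_\lambda=F^-_\lambda E_\kappa$.*

*Proof.* The first sentence follows from (3.1). Put $\Omega_{\kappa\lambda}=(1\otimes\omega_\lambda\otimes1)\omega_\kappa$. Then
$$\varphi_\kappa\varphi_\lambda=Y\big((m\otimes m)\Omega_{\kappa\lambda}\big),\qquad E_\kappa\varphi_\lambda=Y\big((m\otimes mc)\Omega_{\kappa\lambda}\big), \tag{3.4}$$
and (ii) follows from (G3).

By the first line of (3.1), $D_\kappa\varphi_\lambda=Y(\eta)$ for a morphism $\eta:\mathbf 1\to A\otimes V_\lambda$ built from $A$ alone. Hence $\eta=Q_\kappa(\lambda)\omega_\lambda$, with a scalar independent of $M$. For $M=A$ we have $(D_\kappa f)(0)=f(\kappa)$ and $\varphi^A_\lambda(0)=1$. Evaluation at $0$ now gives (i).

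For (iii), we have
$$E_\kappa F^-_\lambda f=l(1\otimes r^-)\,\big(1\otimes1\otimes f\,l(1\otimes r^+)\big)\,(\Omega_{\kappa\lambda}\otimes1).$$
By (1.3), $F^-_\lambda E_\kappa f$ is the same expression with $(c^-\otimes c^+)\Omega_{\lambda\kappa}$ in place of $\Omega_{\kappa\lambda}$. These two morphisms are equal: a crossing slides along a pair of nested cups, so the two crossings cancel. ∎

## 4. Construction of the Weyl group

From now on $A$ and $M$ are non-degenerate, and $v$ is any generic vector in the interior of $\mathfrak a^+$. Then $\deg_v\varphi_\lambda=\lambda$. By (3.4) and induction, $\mathcal H$ is a finitely generated subalgebra of $\mathbb C[\Lambda]$.

Leading terms show that the restrictions of the $T_\nu$ to $\mathcal H$ are distinct. By Dedekind's lemma they are linearly independent over $\mathbb K$. Thus a difference operator is determined by its restriction to $\mathcal H$.

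**Lemma 4.1** — *The coefficients of $D_\kappa$, $E_\kappa$ and $F^\pm_\kappa$ agree with rational functions at all $\mu\in\Lambda^+$ outside a hypersurface of $\mathbb T$.*

*Proof.* Choose $f_i\in\mathcal H$ with $\det(T_\nu f_i)\neq0$, where $-\kappa^*\le\nu\le\kappa$. For an operator preserving $\mathcal H$, apply it to the $f_i$ and solve by Cramer's rule. For $F_\kappa^-$ use (3.3). ∎

We henceforth regard these operators as difference operators. By Zariski density, (3.3) and Proposition 3.3 remain valid.

**Lemma 4.2** — *Let $X=\sum a_\nu T_\nu$. Suppose that $X\varphi_\lambda/\varphi_\lambda=s(\lambda)x^\beta+(\text{lower terms})$ for all $\lambda\in\Lambda^+$. Then $a_\nu=s_\nu x^\beta+(\text{lower terms})$, where $s(\lambda)=\sum_\nu s_\nu q^{(\nu,\lambda)}$.*

*Proof.* Let $x^{\beta'}\sum s'_\nu T_\nu$ be the leading part of $X$. The coefficient of $x^{\beta'}$ in $X\varphi_\lambda/\varphi_\lambda$ is $\sum s'_\nu q^{(\nu,\lambda)}$, which is non-zero for some $\lambda$. So $\beta'$ does not exceed $\beta$, and we may compare coefficients of $x^\beta$. ∎

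**Proposition 4.3** — *We have $\varphi^A_\lambda(\kappa)=\varphi^A_\kappa(\lambda)$. Moreover $d_{\kappa,\nu}=s_{\kappa,\nu}+(\text{lower terms})$, where $\varphi^A_\kappa=\sum_\nu s_{\kappa,\nu}x^\nu$.*

*Proof.* By Lemma 4.2, $d_{\kappa,\nu}=s_{\kappa,\nu}+(\text{lower terms})$ with $Q_\kappa=\sum s_{\kappa,\nu}x^\nu$. By Proposition 3.3(ii) and the same lemma, $\deg_ve_{\kappa,\kappa}=\kappa$. So $s_{\kappa,\kappa}\ne0$ by (3.3). It remains to show that $Q_\kappa=\varphi^A_\kappa$.

Take $M=B=A$ and write $(m\otimes m)\Omega_{\mu\kappa}=\sum_\nu n^\nu_{\mu\kappa}\omega_\nu$. Then
$$D_\mu D_\kappa=\sum_\nu n^\nu_{\mu\kappa}D_\nu,\qquad \varphi^A_\mu\varphi^A_\kappa=\sum_\nu n^\nu_{\mu\kappa}\varphi^A_\nu .$$
Evaluating the first identity at $0$ gives $(D_\kappa f)(\mu)=\sum_\nu n^\nu_{\mu\kappa}f(\nu)$. The second identity then reads $D_\kappa Q_\lambda=\varphi^A_\kappa(\lambda)Q_\lambda$. Since $\deg_vQ_\lambda=\lambda$, comparison of leading terms gives $Q_\kappa(\lambda)=\varphi^A_\kappa(\lambda)$. ∎

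So far we have used only the non-vanishing of the coefficient of $x^\lambda$ in $\varphi_\lambda$. The coefficient of $x^{-\lambda^*}$ enters now. Let $\mathbb K_0$ be the fraction field of $\mathcal H$.

**Proposition 4.4** — *The ring $\mathbb C[\Lambda]$ is integral over $\mathcal H$, and $\mathbb K/\mathbb K_0$ is a finite Galois extension. Its automorphisms have the form $\sigma x^\lambda=c(\lambda)x^{w\lambda}$. The map $\sigma\mapsto w$ identifies the Galois group with a subgroup $W\subset GL(\Lambda)$, and $W\mathfrak a^+=\mathfrak a$.*

*Proof.* Let $S$ be the set of $\nu\ne\kappa$ with $d_{\kappa,\nu}\neq0$. For $h\in\mathcal H$ and $f_\nu\in\mathcal H$ ($\nu\in S$), expand $\sum_{\nu'}d_{\kappa,\nu'}T_{\nu'}h\prod_{\nu\in S}(T_{\nu'}f_\nu-T_\nu f_\nu)$ in two ways. This gives
$$d_{\kappa,\kappa}\,T_\kappa h\prod_{\nu\in S}(T_\kappa f_\nu-T_\nu f_\nu)=\sum_{I\subset S}\ \prod_{\nu\in S\setminus I}(-T_\nu f_\nu)\cdot D_\kappa\Big(h\prod_{\nu\in I}f_\nu\Big). \tag{4.1}$$
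Choose the $f_\nu$ with $T_\kappa f_\nu\ne T_\nu f_\nu$. Then (4.1) shows that the ring $T_\kappa\mathcal H$ lies in a finitely generated $\mathcal H$-submodule of $\mathbb K$. So its elements are integral over $\mathcal H$.

Every monomial of an element $f\in\mathcal H$ is a linear combination of the $T_\kappa f$ with $\kappa\in\Lambda^+$. By non-degeneracy these monomials include all $x^{\pm\lambda}$ with $\lambda\in\Lambda^+$. Hence the rings $T_\kappa\mathcal H$ generate $\mathbb C[\Lambda]$, which is therefore integral over $\mathcal H$.

Let $\sigma$ be a $\mathbb K_0$-embedding of $\mathbb K$ into its algebraic closure. On $\mathcal H$ we have $\sum\sigma(d_{\kappa,\nu})\,\sigma T_\nu=\sum d_{\kappa,\nu}T_\nu$. By Dedekind's lemma, $\sigma T_\kappa$ agrees on $\mathcal H$ with some $T_\nu$. So $\sigma$ maps $\mathbb C[\Lambda]$ into itself. The extension is thus Galois, and $\sigma$ has the stated form because it preserves units. If $w=1$, then $\sigma\varphi_\lambda=\varphi_\lambda$ forces $c=1$.

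Let $f\neq0$ be an invariant Laurent polynomial. It lies in $\mathbb K_0$ and is integral over $\mathcal H$. So there is $h\neq0$ with $hf^n\in\mathcal H$ for all $n\ge0$. Then $\deg_vh+n\deg_vf\in\Lambda^+$ for all $n$, whence
$$\deg_vf\in\Lambda^+ . \tag{4.2}$$
Apply this to $\sum_\sigma\sigma x^\lambda$ for $\lambda$ with trivial stabilizer. We find $\lambda\in W\mathfrak a^+$ for all such $\lambda$, and so $W\mathfrak a^+=\mathfrak a$. ∎

The next step is the only place where $F^\pm_\kappa$ and the twist are needed.

**Proposition 4.5** — *The group $W$ consists of isometries.*

*Proof.* Let $w^\vee$ be the inverse transpose of $w$, so that $\sigma T_\nu\sigma^{-1}=T_{w^\vee\nu}$. A difference operator $X$ preserving $\mathcal H$ agrees with $\sigma X\sigma^{-1}$ on $\mathcal H$, hence equals it. This applies to $D_\kappa$, $E_\kappa$ and $F^+_\kappa$.

For generic $u$, let $eT_\nu$ and $fT_{\nu'}$ be the terms of $E_\lambda$ and $F^+_\kappa$ whose shifts maximize $(\cdot,u)$. By (3.3) and Proposition 3.3(iii), $eT_\nu$ commutes with $x^{2\nu'}fT_{\nu'}$. In other words,
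$$\frac{f\cdot T_{\nu'}e}{e\cdot T_\nu f}=q^{2(\nu,\nu')}. \tag{4.3}$$
The extreme terms for $wu$ are $\sigma(e)T_{w^\vee\nu}$ and $\sigma(f)T_{w^\vee\nu'}$. Compare (4.3) for these terms with the image of (4.3) under $\sigma$. We obtain $(w^\vee\nu,w^\vee\nu')=(\nu,\nu')$.

Now take $u=-v$. Then $\nu'=-\kappa^*$, because $f^+_{\kappa,-\kappa^*}\ne0$ by (3.3) and Proposition 4.3. Choose $w_1$ with $u\in w_1\mathfrak a^+$. Then $\nu=w_1^\vee\lambda$, because $e_{\lambda,\lambda}\neq0$. As $\kappa$ and $\lambda$ vary, both $\nu$ and $\nu'$ span $\mathfrak a$. Hence $w^\vee$ is orthogonal. ∎

**Theorem 4.6** — *The group $W$ is a reflection group with chamber $\mathfrak a^+$; in particular it does not depend on $M$. There is $p\in\mathbb T$ such that, in the variable $z=px$, the Galois action is $z^\lambda\mapsto z^{w\lambda}$ and $\mathcal H$ is the ring of all $W$-invariant Laurent polynomials. The operator $D_\kappa$ is $W$-invariant, and its shifts lie in $\operatorname{conv}(W\kappa)$.*

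*Proof.* The monomial $x^{w\lambda}$ occurs in $\varphi_\lambda$. Hence $w\lambda\le\lambda$ for $\lambda\in\Lambda^+$, and so for all $\lambda\in\mathfrak a^+$. It follows that each orbit meets $\mathfrak a^+$ in exactly one point.

A general point of a facet of $\mathfrak a^+$ lies in $w\mathfrak a^+$ for some $w\neq1$, and is therefore fixed by $w$. Being an isometry, $w$ is the reflection in that facet. No mirror meets the interior of $\mathfrak a^+$. So $\mathfrak a^+$ is a chamber of the group generated by these reflections, and this group is all of $W$.

Let $\alpha$ be a simple root. For the corresponding automorphism, invariance of $\varphi_\lambda$ gives $c(\lambda)=1$ for $\lambda\perp\alpha$. Hence $c(\lambda)=p^{s_\alpha\lambda-\lambda}$ for a suitable value of $p^\alpha$. The simple roots are linearly independent, so a single $p$ serves for all of them.

By (4.2), every invariant can be reduced to zero by subtracting multiples of the $\varphi_\lambda$. The process terminates because $(\cdot,v)$ is positive on $\mathfrak a^+\setminus\{0\}$. Finally, the shifts of $D_\kappa$ form a $W$-stable set of vectors $\le\kappa$, and such a set lies in $\operatorname{conv}(W\kappa)$. ∎

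## 5. Zonal spherical functions

The notation of section 2 now applies to $W$.

**Theorem 5.1** — *There are non-zero parameters in (2.1) such that $d_{\kappa,\kappa}\doteq A_\kappa(z)$ for all $\kappa\in\Lambda^+$.*

The proof is given in section 6. It leads to our main result.

**Theorem 5.2** — *Let $A$ be a non-degenerate Gelfand algebra in a semisimple ribbon category. Then $\mathfrak a^+$ is a chamber of a Weyl group preserving $\Lambda$. For every non-degenerate line bundle $M$ there are $p\in\mathbb T$ and a family $(P_\lambda)$ of Macdonald–Koornwinder polynomials such that*
$$\varphi_\lambda(\mu)\doteq P_\lambda(pq^\mu)\qquad(\lambda,\mu\in\Lambda^+),$$
*with constants independent of $\mu$. For $M=A$ this family is self-dual:*
$$\varphi^A_\lambda(\mu)=\frac{P_\lambda(pq^\mu)}{P_\lambda(p)}=\frac{P_\mu(pq^\lambda)}{P_\mu(p)}.$$

*Proof.* By Theorems 4.6 and 5.1, (2.3) and $D_\kappa1=1$, we have $D_{\kappa_i}-1\doteq\mathcal M_i$ in the variable $z$. The $D_\kappa$ commute with each other, since they are simultaneously diagonal on $\mathcal H$. Their joint eigenspaces in $\mathcal H$ are the lines $\mathbb C\varphi_\lambda$, because the functions $\varphi^A_\lambda$ are distinct.

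Let $X$ be a difference operator preserving $\mathcal H$ and commuting with the $\mathcal M_i$. By Lemma 2.1 it commutes with every $D_\kappa$. So each $\varphi_\lambda$ is an eigenfunction of $X$. The last assertion follows from $\varphi^A_\lambda(0)=1$ and Proposition 4.3. ∎

For quantum groups the hypotheses are easy to check. Let $\mathcal C$ be the category of finite-dimensional weight modules over $U_q(\mathfrak g)$. Let $\Lambda^+$ consist of dominant weights, and let $V_\lambda$ have highest weight $\lambda$. Then (1.1) holds. For one of the two standard braidings, and after replacing $q$ by $q^{-1}$ if necessary,
$$c(b\otimes u)=q^{(\operatorname{wt}b,\operatorname{wt}u)}\,u\otimes b \tag{5.1}$$
whenever $b$ is a weight vector and $u$ is a highest weight vector.

**Proposition 5.3** — *Let $A$ and $B$ be module algebras of the form $\bigoplus V_\lambda$ satisfying (G2). Suppose they have characters $\varepsilon_A,\varepsilon_B$ which are non-zero on the highest and lowest weight vectors of every $V_\lambda$. Then $A$ and $B$ are non-degenerate Gelfand algebras.*

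*Let further $M=\bigoplus_\mu V_{\delta+\mu}$ be an equivariant bimodule. Suppose it has a linear form $\varepsilon_M$, non-zero on highest weight vectors, with $\varepsilon_M(aub)=\varepsilon_A(a)\varepsilon_M(u)\varepsilon_B(b)$. Then $M$ is a non-degenerate line bundle, and*
$$\varphi_\lambda(\mu)=\sum_i\varepsilon_A(e_i)\,\varepsilon_B(e^i)\,q^{(\operatorname{wt}e^i,\ \delta+\mu)},\qquad\text{where }\omega_\lambda=\sum_ie_i\otimes e^i. \tag{5.2}$$

*Proof.* Applying $\varepsilon$ shows that products of highest weight vectors are non-zero, and that highest weight vectors commute in $A$ and in $B$. With (5.1), this gives (G1), (G3) and the conditions of Definition 1.2.

For a highest weight vector $u\in V_{\delta+\mu}$ we have $\varphi_\lambda(\mu)u=\sum q^{(\operatorname{wt}e^i,\delta+\mu)}e_iue^i$. Applying $\varepsilon_M$ gives (5.2).

The weights of $V_\lambda$ have length at most $|\lambda|$. So the only weights projecting orthogonally to $\lambda$ and $-\lambda^*$ in $\mathfrak a$ are the highest and the lowest one, and their terms in (5.2) are non-zero. Thus $M$ is non-degenerate. The cases $M=A$ and $M=B$ give the first assertion. ∎

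Let $A$ be a coideal $*$-subalgebra of the function algebra of a compact quantum group $G_q$. Then (G2) follows from the positivity of the Haar functional, and we may take $\varepsilon_A$ to be the counit. The remaining hypotheses are the familiar ones: the shape of the Plancherel decomposition, and the non-vanishing of the highest weight components of spherical vectors (cf. [L1]). Formula (5.2) is the restriction of the zonal spherical function $\sum\varepsilon(e_i)e^i$ to the torus. No radial part has to be computed.

**Remark 5.4** — Take the algebras $\mathcal B_q^\tau$ of [DN], with $\tau$ finite. The relation $dz_j=q^2z_jd$ of [DN, §4] shows that the part of $U(1)$-weight $k$ of the quantum Hopf fibration specializes to a $\mathcal B_q^{\tau+k}$–$\mathcal B_q^\tau$-bimodule. By [DN, Cor. 4.3] it has the form required above. The map $(\mathrm{id}\otimes\varepsilon)\Phi$ of [DN, Thm. 4.1] supplies $\varepsilon_M$.

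Up to a translation on the torus, (5.2) gives the $(\tau+k+n-2,\tau)$-spherical functions. Theorem 5.2 thus explains why these are Askey–Wilson polynomials. For $\tau=\pm\infty$ one finds little $q$-Jacobi polynomials instead [DN, §5], so non-degeneracy cannot simply be dropped.

The next application has no non-degeneracy hypothesis, and no Lie theory among its hypotheses.

**Theorem 5.5** — *Let $\mathcal D$ be a semisimple ribbon category whose simple objects are exactly $X_\lambda$ ($\lambda\in\Lambda^+$), with $X_0=\mathbf 1$. Suppose that they satisfy (1.1), have positive dimensions, and have twists satisfying $\theta_{\lambda+\mu}=q^{(\lambda,\mu)}\theta_\lambda\theta_\mu$. Then there is a complex semisimple group with character lattice $\Lambda$ and dominant weights $\Lambda^+$ whose tensor product multiplicities are the fusion coefficients $N^\nu_{\lambda\mu}$ of $\mathcal D$.*

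*Proof.* Reversing the braiding if necessary, we may assume $q>1$. Write $|X_\lambda|$ for the dimension.

*The algebra.* Let $\mathcal C=\mathcal D\boxtimes\mathcal D^{\rm op}$, where $\mathcal D^{\rm op}$ has reversed arrows and braiding $c_{Y,X}$. Put $V_\lambda=X_\lambda\boxtimes X_\lambda$, and let $A$ be the Longo–Rehren algebra [LR]. Its multiplication has components $\sum_if_i\boxtimes g_i$, where $f_i:X_\lambda\otimes X_\mu\to X_\nu$ and $g_i:X_\nu\to X_\lambda\otimes X_\mu$ are dual bases. On this component $mc=\theta_\nu(\theta_\lambda\theta_\mu)^{-1}m$. So $A$ is a Gelfand algebra. Taking partial traces gives
$$d_{\kappa,\nu}(\mu)=\frac{N^{\mu+\nu}_{\kappa\mu}\,|X_{\mu+\nu}|}{|X_\kappa|\,|X_\mu|},\qquad \varphi_\kappa(\mu)=\sum_\nu\frac{\theta_{\mu+\nu}}{\theta_\kappa\theta_\mu}\,d_{\kappa,\nu}(\mu). \tag{5.3}$$

*Non-degeneracy.* The numbers $d_{\kappa,\nu}(\mu)$ lie in $[0,1]$. By Frobenius reciprocity, those with $\nu=\kappa$ or $\nu=-\kappa^*$ are at least $|X_\kappa|^{-2}$ when $\mu+\nu\in\Lambda^+$. Also $\theta_{\mu+\nu}/\theta_\mu\doteq q^{(\nu,\mu)}$.

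Let $\mu\to\infty$ along a general lattice ray in the interior of the cone. By (5.3) and Proposition 3.1, $x^\kappa$ occurs in $\varphi_\kappa$. So Proposition 4.3 applies. It shows that the coefficient of $x^{-\kappa^*}$ is $\lim d_{\kappa,-\kappa^*}(\mu)\ne0$. Hence $A$ is non-degenerate.

*The parameters.* Theorem 4.6 gives $-\kappa\in\operatorname{conv}(W\kappa^*)$. By symmetry $|\kappa|=|\kappa^*|$, so $-\kappa\in W\kappa^*$. By (5.3), the product $d_{\kappa,\kappa}\cdot T_\kappa d_{\kappa^*,-\kappa}$ is constant. By Theorem 5.1, each $r_\alpha(u)\,r_\alpha(1/(q_\alpha u))$ is then constant.

Comparing zeros and poles gives $t_\alpha\in\{1,q_\alpha\}$. For even $\alpha$, the four parameters are $\pm q_\alpha^{1/2}$, one of $1,q_\alpha$, and one of $-1,-q_\alpha$. Thus $r_\alpha(u)=g(q_\alpha u)/g(u)$, where $g$ is $1$ or $1-u$, or, for even $\alpha$, possibly $1+u$ or $1-u^2$. Changing the sign of $z^\alpha$ on an orbit of even roots removes the case $1+u$.

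*The polynomials.* Let $R'$ consist of the $\alpha$ with $g=1-u$ and the $2\alpha$ with $g=1-u^2$. Let $\rho'$ and $\Delta$ be its half-sum of positive roots and its Weyl denominator. The operators $\Delta^{-1}\big(\sum_{\nu\in W\kappa}T_\nu\big)\Delta$ commute and preserve the invariant Laurent polynomials. Up to constants they include the $\mathcal M_i$. So $P_\lambda$ is an eigenfunction of all of them, and
$$\Delta P_\lambda=\sum_{\nu\in W(\lambda+\rho')}\pm z^\nu .$$
Taking constant terms against $\Delta(z)\Delta(z^{-1})$, we find that the coefficient of $P_0$ in $P_\lambda P_{\lambda^*}$ is $|W(\lambda+\rho')|/|W\rho'|$.

By (5.3) and the proof of Proposition 4.3, the functions $|X_\lambda|\varphi_\lambda=k_\lambda P_\lambda$ multiply with the coefficients $N^\nu_{\lambda\mu}$. Since $N^{\lambda+\mu}_{\lambda\mu}=N^0_{\lambda\lambda^*}=1$, the map $k$ extends to a character of $\Lambda$ and
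$$k_\lambda k_{\lambda^*}\,|W(\lambda+\rho')|=|W\rho'| .$$
Comparing $\lambda$ and $2\lambda$ for regular $\lambda$ gives $|W\rho'|=|W|$. Hence $R'$ has Weyl group $W$, and $k_\lambda k_{\lambda^*}=1$ for all $\lambda$.

So the $P_\lambda$ are the irreducible characters of the group with root datum $(\Lambda,R')$. Each $N^\nu_{\lambda\mu}$ is $k_{\lambda+\mu-\nu}$ times the corresponding multiplicity for that group. When the multiplicity is non-zero, this factor is positive. By Frobenius reciprocity on both sides it equals $k_{\lambda^*+\nu-\mu}$, which is its inverse. It is therefore $1$. ∎

## 6. Computation of the leading coefficient

In this section we prove Theorem 5.1. We work in the variable $z$ and write $d_\kappa=d_{\kappa,\kappa}$. We first locate the poles of $d_\kappa$, then the zeros. Pole conditions of the following kind are familiar from [GKV].

**Lemma 6.1** — *The poles of $d_\kappa$ on $\mathbb T$ are simple. They lie on the divisors*
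$$q^{i(\alpha,\alpha)/2}z^\alpha=\pm1\qquad\big(\alpha\in R^+,\ i\in\mathbb Z,\ 0\le i<(\kappa,\alpha^\vee)\big),$$
*where the minus sign occurs only for even $\alpha$.*

*Proof.* By (4.1) with $h=1$, the product $d_\kappa\prod_{\nu\in S}(T_\kappa f_\nu-T_\nu f_\nu)$ is a Laurent polynomial for all $f_\nu\in\mathcal H$. Invariants separate orbits. So along an irreducible polar divisor $Z$ we have $q^\kappa z=w(q^\nu z)$ for some $\nu\in S$ and $w\in W$.

This equation defines a coset of $\mathbb T^w$, so $w$ is a reflection $s_\alpha$. Evaluating the characters in $\alpha^\perp$ gives $\nu=\kappa-j\alpha$. Since $|\nu|\le|\kappa|$, we have $0<j\le(\kappa,\alpha^\vee)$.

Put $z'=q^{\kappa-j\alpha/2}z$. The equation becomes $s_\alpha z'=z'$. This means $z'^\alpha=1$, or $z'^\alpha=\pm1$ if $\alpha$ is even, and these are the divisors in the statement. The divisor $Z$ determines $\alpha$ and $j$. So the factors belonging to the other elements of $S$ can be chosen not to vanish on $Z$.

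The remaining factor is $f(q^{j\alpha/2}z')-f(q^{j\alpha/2}s_\alpha z')$. At a general point of $Z$, the point $q^{j\alpha/2}z'$ has trivial stabilizer. Hence some invariant $f$ has non-zero derivative there in the direction $\alpha$. For this $f$ the factor vanishes exactly to first order along $Z$. ∎

**Lemma 6.2** — *Up to a constant, $d_\kappa$ is a product of factors $(1-bz^\alpha)^{\pm1}$ with $b\in\mathbb C^\times$ and $\alpha\in R^+$. For each $\alpha$, there are as many factors in the numerator as in the denominator.*

*Proof.* The $D_\kappa$ commute, so $d_\kappa\,T_\kappa d_\lambda=d_\lambda\,T_\lambda d_\kappa$. We argue as in the Ore–Sato theorem. Let $Z\subset\mathbb T$ be an irreducible divisor, with stabilizer $\Lambda_Z$ under the shifts by $\Lambda$. Record the orders of $d_\kappa$ along the shifts of $Z$ in an element $o_\kappa$ of the group ring $\mathbb Z[\Lambda/\Lambda_Z]$. Then
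$$(1-[\lambda])\,o_\kappa=(1-[\kappa])\,o_\lambda\qquad(\kappa,\lambda\in\Lambda^+). \tag{6.1}$$

Suppose that $Z$ is a zero of $d_\kappa$ and is not of the form $z^\beta=b$. By Lemma 6.1, no shift of $Z$ is a pole. So the sum $|o_\kappa|$ of the coefficients of $o_\kappa$ is positive. Taking first moments in (6.1) gives $|o_\kappa|\lambda=|o_\lambda|\kappa$ in $(\Lambda/\Lambda_Z)\otimes\mathbb Q$ for all $\lambda\in\Lambda^+$. Hence $\Lambda_Z$ has corank at most one.

The equation of $Z$ is an eigenfunction of the shifts in $\Lambda_Z$. So its exponents differ by vectors orthogonal to $\Lambda_Z$, and $Z$ has the form $z^\beta=b$ after all.

We may therefore write $d_\kappa\doteq z^\gamma\prod_i(1-b_iz^{\beta_i})^{k_i}$, with $k_i\in\mathbb Z$ and with $\beta_i$ primitive and $(\beta_i,v)>0$. Theorem 4.6 for $M=A$ shows that every $x^{w\kappa}$ occurs in $\varphi^A_\kappa$. By Proposition 4.3, $w(d_\kappa)=d_{\kappa,w\kappa}$ has leading exponent $0$ for every generic $v$ in the open chamber. Hence $\deg_ud_\kappa=0$ for a dense set of $u\in\mathfrak a$, and
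$$(\gamma,u)+\sum_ik_i\max\big(0,(\beta_i,u)\big)=0\qquad(u\in\mathfrak a).$$
So the $k_i$ belonging to each fixed $\beta$ sum to zero, and $\gamma=0$. Poles occur only in root directions, and therefore so do zeros. ∎

**Lemma 6.3** — *There are rational functions $r_\alpha(u)$ for $\alpha\in R^+$, with $r_\alpha(0)=1$ and with equally many zeros and poles in $\mathbb C^\times$, such that*
$$d_\kappa\doteq\prod_{\alpha\in R^+}\prod_{j=0}^{n_\alpha(\kappa)-1}r_\alpha(q_\alpha^jz^\alpha)\qquad(\kappa\in\Lambda^+).$$
*Moreover $r_\alpha$ depends only on the $W$-orbit of $\alpha$.*

*Proof.* For $Z=\{z^\alpha=b\}$, the map $n_\alpha$ identifies the group ring with $\mathbb Z[y^{\pm1}]$. By (6.1), $o_\kappa=0$ if $n_\alpha(\kappa)=0$, and otherwise $o_\kappa/(1-y^{n_\alpha(\kappa)})$ is independent of $\kappa$.

The integers $n_\alpha(\kappa)$ have no common divisor. So this quotient has at most a simple pole at $y=1$ and no other pole in $\mathbb C^\times$. Therefore
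$$o_\kappa=o\cdot(1+y+\dots+y^{n_\alpha(\kappa)-1})$$
for a fixed $o\in\mathbb Z[y^{\pm1}]$. These elements $o$ define the divisor of $r_\alpha$, and Lemma 6.2 gives the formula.

Let $s$ be a simple reflection, and take $\kappa$ in the relative interior of its facet. Then $s(d_\kappa)=d_\kappa$. Also $s$ permutes the positive roots other than its own, and $n_\alpha(\kappa)>0$ for each of them. Hence $r_{s\alpha}=r_\alpha$ whenever $\alpha$ and $s\alpha$ are both positive. Any two conjugate positive roots are joined by a chain of such steps. ∎

*Proof of Theorem 5.1.* By Lemma 6.3 it suffices to determine $r_\alpha$ for a simple root $\alpha$. Take a lattice vector with $n_\alpha=1$, and add to it a large lattice vector from the relative interior of the facet $\mathfrak a^+\cap\alpha^\perp$. This gives $\kappa\in\Lambda^+$ with $n_\alpha(\kappa)=1$.

By Lemma 6.1, the denominator of $r_\alpha(u)$ divides $1-u$ if $\alpha$ is not even, and divides $(1-u^2)(1-q_\alpha u^2)$ if $\alpha$ is even. Write $r_\alpha$ over this full denominator. By Lemma 6.3, the numerator has the same degree and has constant term $1$. So $r_\alpha$ has the form (2.1) with non-zero parameters. ∎

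## References

[AW] R. Askey, J. Wilson, *Some basic hypergeometric orthogonal polynomials that generalize Jacobi polynomials*, Mem. Amer. Math. Soc. 319 (1985).

[Ch] I. Cherednik, *Double affine Hecke algebras and Macdonald's conjectures*, Ann. of Math. 141 (1995).

[vD] J. F. van Diejen, *Commuting difference operators with polynomial eigenfunctions*, Compositio Math. 95 (1995).

[DN] M. S. Dijkhuizen, M. Noumi, *A family of quantum projective spaces and related q-hypergeometric orthogonal polynomials*, Trans. Amer. Math. Soc. 350 (1998).

[EK] P. Etingof, A. Kirillov Jr., *Representation-theoretic proof of the inner product and symmetry identities for Macdonald's polynomials*, Compositio Math. 102 (1996).

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, *Residue construction of Hecke algebras*, Adv. Math. 128 (1997).

[Ha] S. Han, *Spherical functions of the quantum symmetric pair of type FII*, arXiv:2611.19024.

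[KW] D. Kazhdan, H. Wenzl, *Reconstructing monoidal categories*, Adv. Soviet Math. 16 (1993).

[K1] T. H. Koornwinder, *Askey–Wilson polynomials for root systems of type BC*, Contemp. Math. 138 (1992).

[K2] T. H. Koornwinder, *Askey–Wilson polynomials as zonal spherical functions on the SU(2) quantum group*, SIAM J. Math. Anal. 24 (1993).

[Le] D. Leonard, *Orthogonal polynomials, duality and association schemes*, SIAM J. Math. Anal. 13 (1982).

[L1] G. Letzter, *Quantum symmetric pairs and their zonal spherical functions*, Transform. Groups 8 (2003).

[L2] G. Letzter, *Quantum zonal spherical functions and Macdonald polynomials*, Adv. Math. 189 (2004).

[LS] G. Letzter, J. Stokman, *Macdonald difference operators and Harish-Chandra series*, Proc. London Math. Soc. 97 (2008).

[LR] R. Longo, K.-H. Rehren, *Nets of subfactors*, Rev. Math. Phys. 7 (1995).

[M] I. G. Macdonald, *Orthogonal polynomials associated with root systems*, Sém. Lothar. Combin. 45 (2000).

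[Me] S. Meereboer, *Quantum spherical functions of type χ as Macdonald–Koornwinder polynomials*, arXiv:2502.19232.

[N] M. Noumi, *Macdonald's symmetric polynomials as zonal spherical functions on some quantum homogeneous spaces*, Adv. Math. 123 (1996).

[NDS] M. Noumi, M. S. Dijkhuizen, T. Sugitani, *Multivariable Askey–Wilson polynomials and quantum complex Grassmannians*, Fields Inst. Commun. 14 (1997).

[S] P. Schlösser, *Zonal spherical functions of quantum symmetric pairs*, arXiv:2606.27901.

[VZ] F. Van Oystaeyen, Y. Zhang, *The Brauer group of a braided monoidal category*, J. Algebra 202 (1998).
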